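\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\cc}{\mathbb C}
\newcommand{\un}{\mathbf 1}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\rL}{\operatorname{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\I}{I}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\newtheorem{The}{Theorem}[section]
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{fact}[The]{Fact}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
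\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}

\begin{document}

\title[The Kunze--Stein property for groups acting on trees]{The Kunze--Stein property for locally compact groups acting on trees and hyperbolic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which totally disconnected locally compact groups acting properly on a locally finite tree, or on a hyperbolic graph of bounded valency, have the Kunze--Stein property. They are exactly the groups whose amenable open subgroups have uniformly bounded Haar measure, and they all satisfy the endpoint estimate $\rL^{2,1}\ast\rL^{2,1}\subset\rL^{2,\infty}$. This yields Kunze--Stein groups that are not of type~$\I$, and it applies to all complete Kac--Moody groups over finite fields with hyperbolic Weyl group. We use one of the new groups to disprove Cowling's 1978 conjecture on the integrability of matrix coefficients. The main tool is an inequality for the overlap of two finite measures on the graph, which we prove by random sampling.
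\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

In 1960, Kunze and Stein found that convolution on $\operatorname{SL}_2(\mathbb R)$ obeys an inequality that fails on every noncompact abelian group \cite{KS60}. A unimodular locally compact group $G$ is now called a \emph{Kunze--Stein group} if, for each $1\leq p<2$, there is a constant $C_p$ such that
\begin{equation}\label{eq:KS}
    \norm{f\ast\xi}_2\leq C_p\norm{f}_p\norm{\xi}_2,\qquad f\in\rL^p(G),\ \xi\in\rL^2(G).
\end{equation}
Equivalently, all matrix coefficients of the regular representation lie in $\rL^q(G)$ for every $q>2$. There is one elementary obstruction. If \eqref{eq:KS} holds for some $p>1$, then the amenable open subgroups of $G$ are compact and their Haar measures are bounded.

Few groups are known to have this property. Cowling established it for connected semisimple Lie groups with finite center \cite{Co78}, Nebbia for closed groups of automorphisms of a biregular tree that are transitive on the boundary \cite{Ne88}, and Veca for simply connected simple groups over non-Archimedean local fields \cite{Ve02a}. These are still the three classes listed in the recent paper \cite{Li26}. In rank one, \eqref{eq:KS} has refinements in Lorentz spaces \cite{CMS98}. The sharpest is the endpoint estimate
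$$
    \rL^{2,1}(G)\ast\rL^{2,1}(G)\subset\rL^{2,\infty}(G),
$$
due to Ionescu for Lie groups \cite{Io00} and to Veca for trees \cite{Ve02b}. All these proofs use a compact subgroup acting transitively on a boundary.

Houdayer and Morando have just proved that closed groups acting two-transitively on the boundary of a thick locally finite tree are of type~$\I$ \cite{HM26}. The three classes above therefore consist of type~$\I$ groups. Moreover, for a closed nonamenable group acting minimally on a locally finite tree, \cite{HM26}, \cite{CKM23} and \cite{HR19} give the equivalences in the following line, and \cite{Ne88} gives the implication:
$$
    \rL(G)\text{ amenable}\iff\text{type~$\I$}\iff\text{boundary two-transitive}\implies\text{Kunze--Stein}.
$$
It is natural to ask whether the last arrow can be reversed. We show that it cannot, and we identify the Kunze--Stein groups completely: the elementary obstruction is the only one. Below, $\mu$ is a left Haar measure and $G_v$ is the stabilizer of a vertex $v$.

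\begin{mainthm}\label{thm:main}
Let $G$ be a second countable totally disconnected locally compact group acting continuously and properly on a locally finite tree, or on a Gromov hyperbolic graph of bounded valency. The following conditions are equivalent.
\begin{enumerate}[\rm (i)]
    \item\label{it:amen} The amenable open subgroups of $G$ have uniformly bounded Haar measure.
    \item\label{it:lox} We have $\sup_v\mu(G_v)<\infty$, and no loxodromic element of $G$ normalizes a compact open subgroup.
    \item\label{it:end} The group $G$ is unimodular and $\rL^{2,1}(G)\ast\rL^{2,1}(G)\subset\rL^{2,\infty}(G)$.
    \item\label{it:KS} The group $G$ is a Kunze--Stein group.
    \item\label{it:weak} The inequality \eqref{eq:KS} holds for some $p>1$.
    \item\label{it:prod} There is $c>0$ such that $\mu(XY)\geq c\,\mu(X)\mu(Y)$ for all compact sets $X,Y\subset G$.
\end{enumerate}
\end{mainthm}

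No transitivity, minimality or compact generation is assumed. A nonamenable hyperbolic locally compact group is, modulo a compact normal subgroup, either totally disconnected or a virtually connected simple Lie group of rank one \cite{CCMT15}. Theorem~\ref{thm:main} thus treats the case left open by Cowling's theorem among hyperbolic groups.

Condition~\eqref{it:lox} is easy to check. Let $U(F)$ denote the universal group of Burger and Mozes with local action $F$ (see Subsection~\ref{subsec:universal}).

\begin{maincor}\label{cor:examples}
\leavevmode
\begin{enumerate}[\rm (a)]
    \item Let $F$ be a finite transitive permutation group of degree at least three. Then $U(F)$ is a Kunze--Stein group if and only if a point stabilizer of $F$ fixes no other point. This holds whenever $F$ is primitive and not regular.
    \item Every second countable totally disconnected locally compact group acting continuously, properly and Weyl-transitively on a thick locally finite building with Gromov hyperbolic Weyl group is a Kunze--Stein group.
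\end{enumerate}
\end{maincor}

If $F$ is transitive but not two-transitive, then $U(F)$ is not of type~$\I$ and its von Neumann algebra is not amenable \cite{HR19}. The dihedral group of degree five gives such a Kunze--Stein group. To our knowledge, no Kunze--Stein group outside the type~$\I$ class was known before. Part~(b) covers the complete Kac--Moody groups over finite fields \cite{RR06} with hyperbolic Weyl group, many of which have property~(T) \cite{DJ02}.

Cowling conjectured in \cite[p.~233]{Co78} that, if an irreducible unitary representation of a Kunze--Stein group has one nonzero matrix coefficient in $\rL^p$, where $2<p<\infty$, then all its matrix coefficients are in $\rL^p$. Samei and Wiersma proved that they all belong to $\rL^{p+\varepsilon}$ for every $\varepsilon>0$ \cite[Theorem~5.3]{SW24}. Liang proved the conjecture for the algebraic groups above and for the \textup{CCR} boundary-transitive groups \cite{Li26}. By \cite{HM26}, it therefore holds for all three classes. It is nevertheless false.

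\begin{mainthm}\label{thm:cowling}
There are a closed vertex-transitive Kunze--Stein group $G$ of automorphisms of a regular tree, an irreducible unitary representation $\pi$ of $G$ and a number $2<p<\infty$ such that some nonzero matrix coefficient of $\pi$ belongs to $\rL^p(G)$ and some other matrix coefficient of $\pi$ does not.
\end{mainthm}

\subsection*{Outline of the proof}

The main implication is \eqref{it:lox}~$\Rightarrow$~\eqref{it:end}. It amounts to bounding the measure of the set of $g\in G$ for which a translate $gX$ has a large intersection with $Y$.

Section~\ref{sec:tubes} treats the case where $X$ and $Y$ are geodesic segments. If one segment can be placed along the other in many positions, then it is periodic under a loxodromic element. Willis' scale function then shows that its fixator is exponentially small (Proposition~\ref{prop:tubes}).

In Section~\ref{sec:overlap} we pass to arbitrary sets (Theorem~\ref{thm:overlap}). We replace $X$ and $Y$ by independent random samples. Each sample spans a tree whose number of arcs is linear in the size of the sample. By Ramsey's theorem, a large intersection forces the two trees to run along each other with probability bounded below, and Section~\ref{sec:tubes} applies to each pair of arcs.

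Section~\ref{sec:KS} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:examples}. In Section~\ref{sec:cowling} we prove Theorem~\ref{thm:cowling}, using a Kunze--Stein group that maps onto $\zz/2\ast\zz/2\ast\zz/2$.

\subsection*{Scope and sources of the ideas}

The method needs negative curvature. It does not cover Kac--Moody groups with nonhyperbolic Weyl group. It also leaves open the problem, raised in \cite{HM26}, of characterizing the groups whose von Neumann algebra is amenable.

Random sampling is used here in the manner of computational geometry \cite{HW87,CS89}, and the periodicity argument is a coarse form of a familiar one on words \cite{FW65}. The representation $\pi_0$ of Section~\ref{sec:cowling} is a variant of the regular free products of Bo\.zejko \cite{Bo86}. Liang disproved the version of Cowling's conjecture for cyclic representations by approximating a representation at its critical exponent \cite{Li26}. Our final step uses the same mechanism, and the new point is to achieve it inside an irreducible representation.

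\section{Preliminaries}

\subsection{Trees and hyperbolic graphs}

\begin{center}
\emph{Throughout, $\Gamma$ is a locally finite tree or a connected Gromov hyperbolic graph of bounded valency.}
\end{center}

Its vertex set is $V$, its distance is $d$, and
$$
    (x\,|\,y)_w=\tfrac12\bigl(d(w,x)+d(w,y)-d(x,y)\bigr).
$$
Geodesics are parametrized by intervals of integers. When convenient, we extend a geodesic segment to $\zz$ by keeping it constant beyond its endpoints. We fix $\delta\geq0$ such that geodesics $\gamma,\gamma'$ from $w$ to $x,x'$ always satisfy
\begin{equation}\label{eq:thin}
    d(\gamma(n),\gamma'(n))\leq\delta\qquad\text{for }0\leq n\leq(x\,|\,x')_w,
\end{equation}
and we let $B$ be the largest cardinality of a ball of radius $\delta$. For a tree we take $\delta=0$, so that $B=1$. An automorphism is \emph{loxodromic} if its orbits are quasi-geodesic lines.

\begin{fact}[{\cite[Chapters~2, 5, 7 and~8]{GH90}}]\label{fact:hyp}
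\leavevmode
\begin{enumerate}[\rm (a)]
    \item\label{it:approx} For every $k$ there is $C$ such that any union of $k$ geodesic segments admits a map $f$ to a metric tree with $\abs{d(f(x),f(y))-d(x,y)}\leq C$ for all $x,y$.
    \item\label{it:fellow} For every $R$ there is $C$ with the following property. If the initial points of two geodesic segments $\tau,\tau'$, both parametrized from $0$, are within distance $R$, and so are their terminal points, then $d(\tau(u),\tau'(u))\leq C$ for all $u$.
    \item\label{it:axis} For every $R$ there is $C$ with the following property. Let $h\in\Aut(\Gamma)$ and $w\in V$ satisfy $(h^{-1}w\,|\,hw)_w\leq R$ and $d(w,hw)>C$. Then $h$ is loxodromic. Moreover, for any geodesic line $A$ from its repelling to its attracting point, there is an increasing sequence $(t_j)_{j\in\zz}$ with $d(h^jw,A(t_j))\leq C$.
\end{enumerate}
\end{fact}

If $\Gamma$ is a tree and $R=0$, these statements hold with $C=0$. In that case, all errors on distances in Sections~\ref{sec:tubes} and~\ref{sec:overlap} vanish. Bounded valency serves only to count the vertices in balls whose radius is such an error, which is why it is not needed for trees.

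\subsection{Proper actions and the scale}

\begin{center}
\emph{Throughout, $G$ is a second countable totally disconnected locally compact group acting on $\Gamma$ with compact open vertex stabilizers.}
\end{center}

We write $G_{x,y}=G_x\cap G_y$. Since $G_{gv}=gG_vg^{-1}$, the condition $\sup_v\mu(G_v)<\infty$ forces $G$ to be unimodular. The \emph{scale} of $h\in G$ is the positive integer
$$
    s(h)=\min_U\,[hUh^{-1}:U\cap hUh^{-1}],
$$
where $U$ ranges over the compact open subgroups. Willis proved that $s(h^j)=s(h)^j$ for all $j\geq0$ \cite{Wi94,Wi01}.

\begin{Lem}\label{lem:scale}
Assume condition~\eqref{it:lox} of Theorem~\ref{thm:main}. If $h\in G$ is loxodromic, $z\in V$ and $j\geq0$, then $\mu(G_{z,h^jz})\leq2^{-j}\mu(G_z)$.
\end{Lem}

\begin{proof}
If $s(h)=1$, then $hUh^{-1}\subset U$ for some compact open subgroup $U$. Unimodularity gives equality, contrary to the assumption. Hence $s(h)\geq2$, and the index of $G_{z,h^jz}$ in $h^jG_zh^{-j}$ is at least $s(h^j)\geq2^j$.
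\end{proof}

\subsection{Convolution inequalities}\label{subsec:conv}

Let $\lambda$ be the left regular representation. By duality, \eqref{eq:KS} is equivalent to
$$
    \norm{\ps{\lambda(\cdot)\xi}{\eta}}_q\leq C_p\norm{\xi}_2\norm{\eta}_2,\qquad\tfrac1p+\tfrac1q=1.
$$
The space $\rL^{2,\infty}$ is normable, so a bilinear map from $\rL^{2,1}\times\rL^{2,1}$ to $\rL^{2,\infty}$ can be tested on characteristic functions. For unimodular $G$, the inclusion in condition~\eqref{it:end} therefore means that there is $C$ such that
\begin{equation}\label{eq:endpoint}
    \mu\{g\in G\mid\mu(gX\cap Y)\geq t\}\leq C\,\frac{\mu(X)\mu(Y)}{t^2}
\end{equation}
for all $t>0$ and all Borel sets $X,Y\subset G$ of finite measure.

We also use the strong form of F{\o}lner's condition \cite{EG67}. For every compact subset $X$ of an amenable locally compact group, there is a compact set $Y$ of positive measure with $\mu(XY)\leq2\mu(Y)$.

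\subsection{Universal groups}\label{subsec:universal}

Let $\Omega$ be a finite set with at least three elements and let $T$ be the regular tree of degree $\abs\Omega$. Give each geometric edge $e$ a color $\kappa(e)\in\Omega$, so that each color occurs exactly once at each vertex. For $g\in\Aut(T)$ and a vertex $x$, define $g_x\in\Sym(\Omega)$ by $g_x\kappa(e)=\kappa(ge)$ for the edges $e$ at $x$. Given $F\leq\Sym(\Omega)$, not necessarily transitive, the \emph{universal group} \cite{BM00} is the closed subgroup
$$
    U(F)=\{g\in\Aut(T)\mid g_x\in F\text{ for all }x\}.
$$
It contains the color-preserving automorphisms, so it is vertex-transitive.

\begin{Lem}\label{lem:universal}
Let $G=U(F)$ and let $e$ be an edge at a vertex $x$.
\begin{enumerate}[\rm (a)]
    \item\label{it:local} The map $g\mapsto g_x$ sends $G_x$ onto $F$. If $f\in F$ fixes $\kappa(e)$, then $f=g_x$ for some $g\in G_x$ that fixes pointwise the half-tree on the other side of $e$.
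    \item\label{it:universal-ii} If, for every $\omega\in\Omega$, the stabilizer $F_\omega$ fixes no point other than $\omega$, then $G$ satisfies condition~\eqref{it:lox} of Theorem~\ref{thm:main}.
\end{enumerate}
\end{Lem}

\begin{proof}
\eqref{it:local} Encode each vertex by the word of colors read from $x$, and apply $f$ to every letter. This gives an element of $G_x$ all of whose local permutations equal $f$. If $f$ fixes $\kappa(e)$, we may modify it to be the identity on the other side of $e$.

\eqref{it:universal-ii} If $e=\{x,y\}$, then $G_{x,y}$ has index $\abs{F\kappa(e)}$ in both $G_x$ and $G_y$. So all vertex stabilizers have the same measure. Suppose that a loxodromic element $h$ normalizes a compact open subgroup $U$. The fixed set of $U$ in the geometric realization of $T$ is a nonempty $h$-invariant subtree, so it contains the axis of $h$. But $U$ contains the fixator of a ball. By~\eqref{it:local}, applied at a distant vertex of the axis, this fixator moves the axis, a contradiction.
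\end{proof}

\section{From loxodromic elements to geodesic tubes}\label{sec:tubes}

This section bounds the measure of the set of elements that carry one geodesic segment close to another of comparable length.

\begin{Prop}\label{prop:tubes}
Assume condition~\eqref{it:lox} of Theorem~\ref{thm:main}. Let $R\geq0$, with $R=0$ if $\Gamma$ is a tree. There is a constant $C_R$ such that, for all $x,y\in V$ and every geodesic segment $\sigma$ of length at most $2d(x,y)+2R$,
$$
    \mu\{g\in G\mid d(gx,\sigma)\leq R\text{ and }d(gy,\sigma)\leq R\}\leq C_R.
$$
\end{Prop}

\begin{proof}
In this proof, $O(1)$ denotes a quantity bounded in terms of $\Gamma$ and $R$. Put $n=d(x,y)$. For every $g$ in the set considered, there are parameters $s,s'$ of $\sigma$ with
$$
    d(gx,\sigma(s))\leq R,\qquad d(gy,\sigma(s'))\leq R.
$$
Since we may reverse $\sigma$, it is enough to bound the measure of the set $E$ of those $g$ for which one can take $s\leq s'$. Let $S$ be the set of values of $s$ that occur in this way.

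\smallskip
\noindent\textbf{Step 1.}\enspace We have $\abs{s'-s-n}\leq2R$. For a given $s\in S$, the pair $(gx,gy)$ therefore takes $O(1)$ values. Each value corresponds to a left coset of $G_{x,y}$, so
\begin{equation}\label{eq:count}
    \mu(E)\leq O(1)\,\abs S\,\mu(G_{x,y}).
\end{equation}
Let $p_0\geq1$ be an integer that is large compared with the distance errors in Step~2. These errors do not depend on $p_0$. Since $\sup_v\mu(G_v)<\infty$, we may assume that $\abs S\geq\max\{32p_0,4R+1\}$.

As $\abs S\leq2n+2R+1$, we have $n\geq R$, so $S$ lies in an interval of length $4n$. It contains a $p_0$-separated subset with at least $\abs S/p_0$ elements. Hence there are $s,s+p\in S$ with
\begin{equation}\label{eq:period}
    p_0\leq p\leq\frac{8p_0n}{\abs S}\leq\frac n4.
\end{equation}

\smallskip
\noindent\textbf{Step 2.}\enspace Let $g,g'\in E$ correspond to $s$ and $s+p$, and let $\tau$ be a geodesic with $\tau(0)=x$ and $\tau(n)=y$. By Fact~\ref{fact:hyp}\eqref{it:fellow}, for $0\leq u\leq n$, the points $g\tau(u)$ and $g'\tau(u)$ are within $O(1)$ of $\sigma(s+u)$ and $\sigma(s+p+u)$ respectively. So $h=g^{-1}g'$ satisfies
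$$
    d(h\tau(u),\tau(u+p))=O(1),\qquad0\leq u\leq n-p.
$$
Put $z=\tau(p)$ and $z'=\tau(n-p)$. For $w\in\{z,z'\}$ we get $(h^{-1}w\,|\,hw)_w=O(1)$ and $d(w,hw)=p+O(1)\leq2p$. By Fact~\ref{fact:hyp}\eqref{it:axis}, the element $h$ is loxodromic. Moreover, if $A$ is a geodesic line from its repelling to its attracting point, there are $t'$ and an increasing sequence $(t_j)$ with
$$
    d(z',A(t'))=O(1),\qquad d(h^jz,A(t_j))=O(1).
$$
We have $d(z,z')=n-2p$ and $d(hz,z')=n-3p+O(1)$. Thus $t'$ lies on the same side of $t_0$ as $t_1$, and $t'=t_0+n-2p+O(1)$.

Take $j=\lfloor n/4p\rfloor$. Then $d(z,h^jz)\leq2jp\leq n-2p$, so $t_0\leq t_j\leq t'+O(1)$. By Fact~\ref{fact:hyp}\eqref{it:fellow}, the vertex $h^jz$ is within $O(1)$ of $\tau$.

\smallskip
\noindent\textbf{Step 3.}\enspace An element of $G_{x,y}$ sends $\tau$ to a geodesic with the same endpoints. By \eqref{eq:thin}, it moves $z$ and $h^jz$ by $O(1)$. The subgroup of $G_{x,y}$ fixing these two vertices therefore has index $O(1)$, and Lemma~\ref{lem:scale} gives
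$$
    \mu(G_{x,y})\leq O(1)\,\mu(G_{z,h^jz})\leq O(1)\,2^{-j}\sup_v\mu(G_v).
$$
By \eqref{eq:period}, we have $j\geq\lfloor\abs S/32p_0\rfloor$. The right-hand side of \eqref{eq:count} is thus bounded independently of $x$, $y$ and $\sigma$.
\end{proof}

\section{From geodesic tubes to arbitrary measures}\label{sec:overlap}

Let $\alpha$ and $\beta$ be finite positive measures on $V$, with total masses $\norm\alpha$ and $\norm\beta$. Their \emph{overlap function} on $G$ is
$$
    \ov_{\alpha,\beta}(g)=\sum_{v\in V}\min\{\alpha(g^{-1}v),\beta(v)\}.
$$
The goal of this section is the following inequality.

\begin{The}\label{thm:overlap}
Assume condition~\eqref{it:lox} of Theorem~\ref{thm:main}. There is a constant $C$ such that, for all finite positive measures $\alpha,\beta$ on $V$ and all $t>0$,
$$
    \mu\{g\in G\mid\ov_{\alpha,\beta}(g)\geq t\}\leq C\,\frac{\norm\alpha\norm\beta}{t^2}.
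$$
\end{The}

\subsection{Links of a finite set}

Fix a vertex $o$. For every other vertex, choose a neighbor closer to $o$. This defines a spanning tree $\TT$ rooted at $o$, in which the path $\gamma_z$ from $o$ to any vertex $z$ is a geodesic of $\Gamma$. The \emph{depth} of a vertex is its distance to the root, and $z\wedge z'$ denotes the deepest vertex common to $\gamma_z$ and $\gamma_{z'}$. By the triangle inequality,
\begin{equation}\label{eq:meet}
    d(o,z\wedge z')\leq(z\,|\,z')_o.
\end{equation}

\begin{Def}
Let $P\subset V$ be finite. A vertex is \emph{$P$-marked} if it equals $z\wedge z'$ for some $z,z'\in P$. A \emph{link} of $P$ is a pair $(a,a')$ of $P$-marked vertices such that either $a=a'$, or $a$ is the last $P$-marked vertex before $a'$ on $\gamma_{a'}$. For $l\geq0$, we denote by $\sigma(a,a',l)$ the part of $\gamma_{a'}$ within distance $l$ of $a$.
\end{Def}

The points of $P$ are $P$-marked. There are at most $2\abs P$ marked vertices, hence at most $4\abs P$ links. Each $\sigma(a,a',l)$ is a geodesic segment of length at most $2l$.

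\begin{Lem}\label{lem:link}
Let $Q\subset V$ be finite and let $z\in Q$. If a subsegment $\iota$ of $\gamma_z$ has length at most $l$ and contains a $Q$-marked vertex, then $\iota\subset\sigma(b,b',l)$ for some link $(b,b')$ of $Q$.
\end{Lem}

\begin{proof}
Let $b$ be the deepest $Q$-marked vertex of $\iota$. If $b=z$, put $b'=b$. Otherwise, let $b'$ be the next $Q$-marked vertex on $\gamma_z$. In both cases $\iota\subset\gamma_{b'}$, and every vertex of $\iota$ is within distance $l$ of $b$.
\end{proof}

\subsection{Interlacing}

The next lemma is purely geometric. It says that sufficiently many points can be shared out between two sets so that the trees spanned by these sets run along each other.

\begin{Lem}\label{lem:interlace}
There are constants $k$ and $R$, depending only on $\Gamma$, with $R=0$ if $\Gamma$ is a tree, such that the following holds. Let $g\in\Aut(\Gamma)$ and let $z_1,\ldots,z_k\in V$, with repetitions allowed. There are disjoint sets $I,J\subset\{1,\ldots,k\}$ such that, for all finite sets
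$$
    P\supset\{g^{-1}z_i\mid i\in I\},\qquad Q\supset\{z_j\mid j\in J\},
$$
there are a link $(a,a')$ of $P$ and a link $(b,b')$ of $Q$ for which
\begin{equation}\label{eq:aligned}
    ga\text{ and }ga'\text{ are within distance $R$ of }\sigma\bigl(b,b',d(a,a')+R\bigr).
\end{equation}
\end{Lem}

\begin{proof}
We work with two rooted spanning trees: $\TT_1=g\TT$ with root $o_1=go$, and $\TT_2=\TT$ with root $o_2=o$. Paths and meets in $\TT_\epsilon$ are denoted by $\gamma^\epsilon_z$ and $\wedge_\epsilon$.

The order of the constants matters. In Step~2 we choose an integer $m$ in terms of $B$ alone. In Step~1 we choose $k$ in terms of $m$. The errors $O(1)$ are then allowed to depend on $\delta$ and $k$.

\smallskip
\noindent\textbf{Step 1.}\enspace We arrange $m$ of the points along a segment. Apply Fact~\ref{fact:hyp}\eqref{it:approx} to the union of the $2k$ geodesics $\gamma^\epsilon_{z_i}$, and let $f$ be the resulting map. After inserting edges of length zero, the tree spanned by $f(o_1)$, $f(o_2)$ and the $f(z_i)$ becomes a trivalent tree with $k+2$ leaves, one for each of these points.

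If $k$ is large enough, this tree contains a simple path with $3m+2$ interior vertices. Each of them carries a side branch, and at most two side branches contain a root. So there are $m$ consecutive interior vertices whose side branches contain no root. Pick a leaf in each of these branches, and renumber the corresponding points as $z_1,\ldots,z_m$. Parametrize the path by arc length as $s\mapsto p(s)$, so that the $m$ vertices are $p(s_1),\ldots,p(s_m)$ with $s_1\leq\cdots\leq s_m$.

Each root is attached either before the first of these vertices or after the last one. We call it a \emph{left} or a \emph{right} root accordingly. Define the \emph{level} of a vertex $x$ by
$$
    \lev_\epsilon(x)=
    \begin{cases}
        s_1+d(o_\epsilon,x)-d(f(o_\epsilon),p(s_1))&\text{if $o_\epsilon$ is a left root},\\
        s_m-d(o_\epsilon,x)+d(f(o_\epsilon),p(s_m))&\text{if $o_\epsilon$ is a right root}.
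    \end{cases}
$$
Since $f$ distorts distances by $O(1)$, a left root has the following two properties.
\begin{enumerate}[\rm (1)]
    \item For $i<j$, the number $(z_i\,|\,z_j)_{o_\epsilon}$ differs by at most $C_1=O(1)$ from the depth $n_i$ that corresponds to the level $s_i$.
    \item Let $s\in[s_1,s_j]$. The path $\gamma^\epsilon_{z_j}$ has a vertex of level $s+O(1)$, and every vertex $x$ of this path satisfies $d(f(x),p(s))\leq\abs{\lev_\epsilon(x)-s}+O(1)$.
\end{enumerate}
A right root has the same properties with the order reversed.

\smallskip
\noindent\textbf{Step 2.}\enspace We locate the meets. Suppose that $o_\epsilon$ is a left root. Call a triple $h<i<j$ \emph{tight} if $z_i\wedge_\epsilon z_j$ has depth at least $n_h'=\lfloor n_h-C_1\rfloor$.

Fix $h$ and $B+1$ indices larger than $h$. If $n'_h\leq0$, any two of them form a tight triple with $h$. Otherwise, by (1) and \eqref{eq:thin}, the corresponding $B+1$ vertices $\gamma^\epsilon_{z_i}(n_h')$ are pairwise within distance $\delta$. Two of them coincide, and we again obtain a tight triple. Thus every set of $B+2$ indices contains a tight triple.

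By Ramsey's theorem, there is a subsequence of any prescribed length in which all triples are tight, provided that $m$ is large enough in terms of $B$ and of that length. The argument for a right root is symmetric. We apply it to the two roots in turn, choosing $m$ so that eleven points remain, and we renumber them as $z_1,\ldots,z_{11}$. Put
$$
    \pi_1=\gamma^1_{z_{11}}\text{ or }\gamma^1_{z_1},\qquad\pi_2=\gamma^2_{z_{10}}\text{ or }\gamma^2_{z_2},
$$
taking the first choice for a left root and the second for a right root. Tightness, property~(1) and \eqref{eq:meet} give the following statement.
\begin{enumerate}[\rm (1)]
    \setcounter{enumi}{2}
    \item For $3\leq i\leq9$, the meet in $\TT_\epsilon$ of $z_i$ with the endpoint of $\pi_\epsilon$ has its level in $[s_{i-1}-O(1),\,s_{i+1}+O(1)]$.
\end{enumerate}

\smallskip
\noindent\textbf{Step 3.}\enspace In the new numbering, take $I=\{1,4,8,11\}$ and $J=\{2,6,10\}$. Let $P$ and $Q$ be as in the statement. By (3), the path $\pi_2$ contains a $Q$-marked vertex $b_0$ whose level $v$ lies in $[s_5,s_7]$ up to $O(1)$. Likewise, $\pi_1$ contains the images under $g$ of two $P$-marked vertices, whose levels lie in $[s_3,s_5]$ and $[s_7,s_9]$ up to $O(1)$.

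Consider all images of $P$-marked vertices on $\pi_1$ between these two, inclusive. Either two consecutive ones have levels that enclose $v$, or one of them has level $v+O(1)$. In both cases we get a link $(a,a')$ of $P$ such that $v$ is within $O(1)$ of the interval bounded by $\lev_1(ga)$ and $\lev_1(ga')$. This interval has length $d(a,a')$ and lies in $[s_3,s_9]$ up to $O(1)$.

By (2), there are vertices $x,x'$ of $\pi_2$ whose levels agree with those of $ga,ga'$ up to $O(1)$, and then $d(x,ga)$ and $d(x',ga')$ are $O(1)$. The subsegment of $\pi_2$ spanned by $x$, $x'$ and $b_0$ has length at most $d(a,a')+O(1)$. Lemma~\ref{lem:link} provides a link $(b,b')$ of $Q$ satisfying \eqref{eq:aligned}, where $R$ is a bound for the errors.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:overlap}}

\begin{proof}
Let $k$ and $R$ be given by Lemma~\ref{lem:interlace}. For finite sets $P,Q\subset V$, let $E(P,Q)$ be the open set of all $g\in G$ that satisfy \eqref{eq:aligned} for some link of $P$ and some link of $Q$. Applying Proposition~\ref{prop:tubes} to each pair of links, we get
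$$
    \mu(E(P,Q))\leq16\,C_R\,\abs P\abs Q.
$$
Now let $P$ and $Q$ be the supports of independent Poisson processes on $V$ with intensities $\alpha/t$ and $\beta/t$. Then
\begin{equation}\label{eq:expectation}
    \int_G\mathbb P\bigl(g\in E(P,Q)\bigr)\,{\rm d}\mu(g)=\mathbb E\,\mu(E(P,Q))\leq16\,C_R\,\frac{\norm\alpha\norm\beta}{t^2}.
\end{equation}

Fix $g$ with $\ov_{\alpha,\beta}(g)\geq t$. There is a probability measure $\zeta$ on $V$ with $\zeta\leq g\alpha/t$ and $\zeta\leq\beta/t$. We may therefore realize $P$ and $Q$ so that $gP$ and $Q$ contain the supports of two independent Poisson processes of intensity $\zeta$. These two processes can be generated by drawing a Poisson number, of mean $2$, of independent points of law $\zeta$, and assigning each point to one process or the other by a fair coin.

With probability $e^{-2}2^k/k!$, exactly $k$ points are drawn. Given these points, Lemma~\ref{lem:interlace} provides sets $I$ and $J$. With probability at least $2^{-k}$, the coins assign the points indexed by $I$ to $gP$ and those indexed by $J$ to $Q$. In that event $g\in E(P,Q)$. Hence $\mathbb P(g\in E(P,Q))\geq e^{-2}/k!$, and \eqref{eq:expectation} proves the theorem with $C=16\,e^2k!\,C_R$.
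\end{proof}

\section{From the overlap inequality to the Kunze--Stein property}\label{sec:KS}

\subsection{Matrix coefficients of the regular representation}

\begin{Prop}\label{prop:coefficients}
Assume condition~\eqref{it:lox} of Theorem~\ref{thm:main}. Then \eqref{eq:endpoint} holds. Moreover, for every $q>2$, the norms $\norm{\ps{\lambda(\cdot)\xi}{\eta}}_q$ are bounded as $\xi,\eta$ range over the unit vectors of $\rL^2(G)$.
\end{Prop}

\begin{proof}
Let $\alpha$ and $\beta$ be the images of $\un_X\mu$ and $\un_Y\mu$ under the orbit map $g\mapsto go$. Then $\mu(gX\cap Y)\leq\ov_{\alpha,\beta}(g)$, so \eqref{eq:endpoint} follows from Theorem~\ref{thm:overlap}.

For the second assertion, let $\alpha$ and $\beta$ be the images of the probability measures $\abs\xi^2\mu$ and $\abs\eta^2\mu$. The Cauchy--Schwarz inequality on each fiber of the orbit map gives
$$
    \abs{\ps{\lambda(g)\xi}{\eta}}\leq\sum_{v\in V}\sqrt{\alpha(g^{-1}v)\beta(v)}.
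$$
If $x,y>0$ and $2^j\leq\sqrt{y/x}<2^{j+1}$, then $\sqrt{xy}\leq2\min\{2^jx,2^{-j}y\}$. Therefore
$$
    \abs{\ps{\lambda(g)\xi}{\eta}}\leq2\sum_{j\in\zz}c_j(g),\qquad\text{where }c_j=\ov_{2^j\alpha,\,2^{-j}\beta}.
$$
We have $c_j\leq2^{-\abs j}$ everywhere, and $\mu\{c_j\geq t\}\leq Ct^{-2}$ by Theorem~\ref{thm:overlap}. Thus
$$
    \norm{c_j}_q^q\leq\int_0^{2^{-\abs j}}qt^{q-1}\,Ct^{-2}\,{\rm d}t=\frac{Cq}{q-2}\,2^{-\abs j(q-2)}.
$$
So $\sum_j\norm{c_j}_q$ is bounded in terms of $C$ and $q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Vertex stabilizers are amenable and open. If a loxodromic element $h$ normalizes a compact open subgroup $U$, then $U\langle h\rangle$ is an amenable open subgroup of infinite measure. This proves \eqref{it:amen}~$\Rightarrow$~\eqref{it:lox}.

Condition~\eqref{it:lox} implies unimodularity. It then implies \eqref{it:end} and \eqref{it:KS}, by Proposition~\ref{prop:coefficients} and Subsection~\ref{subsec:conv}. Clearly \eqref{it:KS}~$\Rightarrow$~\eqref{it:weak}.

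Let $X,Y$ be compact sets with $\mu(Y)>0$. Every $g\in X$ satisfies $\mu(gY\cap XY)=\mu(Y)$. If \eqref{it:end} holds, we apply \eqref{eq:endpoint} to the sets $Y$ and $XY$ with $t=\mu(Y)$ and obtain
$$
    \mu(X)\leq C\,\frac{\mu(XY)}{\mu(Y)},
$$
which is \eqref{it:prod}. If \eqref{it:weak} holds, the identity $\ps{\un_X\ast\un_Y}{\un_{XY}}=\mu(X)\mu(Y)$ gives
$$
    \mu(X)^{2-2/p}\leq C_p^2\,\frac{\mu(XY)}{\mu(Y)}.
$$
If $X$ lies in an amenable open subgroup, we can choose $Y$ with $\mu(XY)\leq2\mu(Y)$. Either of the two displayed inequalities then bounds $\mu(X)$ by a constant. By inner regularity, each of \eqref{it:weak} and \eqref{it:prod} implies~\eqref{it:amen}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:examples}}

\begin{proof}
(a) The condition is sufficient by Lemma~\ref{lem:universal}\eqref{it:universal-ii} and Theorem~\ref{thm:main}. Conversely, suppose that $F_\omega$ fixes $\omega'\neq\omega$. By transitivity $F_\omega=F_{\omega'}$. Consider a line colored alternately by $\omega$ and $\omega'$. The fixator of any one of its edges fixes the whole line. So the fixator of the line is compact and open, and it is normalized by a color-preserving translation along the line. Condition~\eqref{it:lox} fails.

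If $F$ is primitive and not regular, then $F_\omega$ is maximal and not normal. It is therefore self-normalizing, which means that it fixes only $\omega$.

(b) The chamber graph has bounded valency, and it is hyperbolic because the Weyl group is \cite[Chapter~18]{Da08}. The group $G$ is generated by the compact stabilizers of the panels of one chamber. So it is unimodular, and all chamber stabilizers have the same measure. By thickness and Weyl-transitivity, the $G_c$-orbit of a chamber $c'$ has at least $2^{d(c,c')}$ elements.

If $h$ normalizes a compact open subgroup $U$, then the orbits $Uh^nc$ all have the same size. Hence the orbits $G_ch^nc$ have bounded size, and $d(c,h^nc)$ is bounded. So $h$ is not loxodromic, and condition~\eqref{it:lox} holds.
\end{proof}

\section{From a discrete quotient to the failure of Cowling's conjecture}\label{sec:cowling}

For $i\in\{1,2,3\}$, let $\Omega_i$ be the set of $i$-element subsets of $\{1,\ldots,7\}$. Let $F=\Sym(7)$ act on $\Omega=\Omega_1\sqcup\Omega_2\sqcup\Omega_3$, and put $G=U(F)$. This group acts on the regular tree $T$ of degree $63$. The only nonempty proper subsets preserved by $F_\omega$ are $\omega$ and its complement, and the complement is not in $\Omega$. By Lemma~\ref{lem:universal} and Theorem~\ref{thm:main}, $G$ is a Kunze--Stein group. We fix a vertex $o$ and normalize $\mu(G_o)=1$.

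An edge has \emph{type} $i$ if its color lies in $\Omega_i$. Let
$$
    \Lambda=\langle r_1,r_2,r_3\mid r_1^2=r_2^2=r_3^2=1\rangle.
$$
For $g\in G$, put $\bar g=r_{i_1}\cdots r_{i_n}$, where $i_1,\ldots,i_n$ are the types along any path from $o$ to $go$. Since $G$ preserves types, $g\mapsto\bar g$ is a surjective homomorphism $G\to\Lambda$. Its kernel $N$ contains all vertex stabilizers.

\subsection{A representation at its critical exponent}

Let $W\subset\cc^7$ be the space of vectors with sum zero, an irreducible representation of $F$ of dimension $6$. For $\omega\in\Omega$, let $u_\omega\in W$ be the normalized orthogonal projection of $\un_\omega$. We have $fu_\omega=u_{f\omega}$, and $u_\omega$ spans the space of $F_\omega$-invariant vectors. The inner product $\ps{u_\omega}{u_{\omega'}}$ is a positive multiple of $7\abs{\omega\cap\omega'}-\abs\omega\abs{\omega'}\neq0$, and the vectors $u_\omega$ are pairwise nonproportional. Together with Schur's lemma, this gives
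\begin{equation}\label{eq:angles}
    0<\abs{\ps{u_\omega}{u_{\omega'}}}<1\quad(\omega\neq\omega'),\qquad\sum_{\omega'\in\Omega}\abs{\ps{u_\omega}{u_{\omega'}}}^2=\frac{63}6.
\end{equation}

We glue copies of $W$ along the edges of $T$. For a vertex $x\neq o$, let $x'$ be its neighbor towards $o$ and let $\omega(x)$ be the color of $\{x,x'\}$. Put
$$
    \HH=W\oplus\bigoplus_{x\neq o}u_{\omega(x)}^\perp.
$$
Define isometries $j_x:W\to\HH$ recursively. The map $j_o$ is the inclusion of the first summand. For $x\neq o$, the map $j_x$ sends $u_{\omega(x)}$ to $j_{x'}u_{\omega(x)}$, and it identifies $u_{\omega(x)}^\perp$ with the summand indexed by $x$. Each edge $e=\{x,y\}$ then determines a unit vector $\xi_e=j_xu_{\kappa(e)}=j_yu_{\kappa(e)}$.

Suppose that the geodesic from $x$ to $y\neq x$ has colors $\omega_1,\ldots,\omega_n$. Expanding the recursion up to the last common ancestor of $x$ and $y$, we find
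\begin{equation}\label{eq:markov}
    \ps{j_xw}{j_yw'}=\ps{w}{u_{\omega_1}}\Bigl(\prod_{l=1}^{n-1}\ps{u_{\omega_l}}{u_{\omega_{l+1}}}\Bigr)\ps{u_{\omega_n}}{w'}.
\end{equation}
Each factor is preserved by the local permutation at the corresponding vertex. Hence the formula
$$
    \pi_0(g)\,j_xw=j_{gx}(g_xw)
$$
defines a unitary representation of $G$ on $\HH$. It is continuous because every vector $j_xw$ has an open stabilizer. Fix an edge $e_0$ at $o$, and put $\xi=\xi_{e_0}$ and $\varphi(g)=\ps{\pi_0(g)\xi}{\xi}$.

\begin{Lem}\label{lem:irreducible}
The restriction of $\pi_0$ to $N$ is irreducible.
\end{Lem}

\begin{proof}
Let $K\leq N$ be the fixator of $e_0$, and let $p_K$ be the projection onto the $K$-invariant vectors. Let $x$ be a vertex and let $e$ be the edge at $x$ that leads towards $e_0$, with $e=e_0$ if $x\in e_0$. By Lemma~\ref{lem:universal}\eqref{it:local}, the group $K\cap G_x$ acts on $j_xW$ through the whole of $F_{\kappa(e)}$. Averaging over it shows that $p_Kj_xW=\cc\,p_K\xi_e$. By induction on the distance from $x$ to $e_0$, we get $p_K\HH=\cc\xi$.

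Each $G_x\leq N$ acts irreducibly on $j_xW$. An $N$-invariant subspace containing $\xi_e$ therefore contains $j_xW$ for both endpoints $x$ of $e$. As $T$ is connected, $\xi$ is cyclic for $N$. An operator commuting with $\pi_0(N)$ preserves $\cc\xi$, so it is scalar.
\end{proof}

For $p\geq2$, define a $3\times3$ matrix $M=M(p)$ by
$$
    M_{ij}=\sum_{\omega'\in\Omega_j\setminus\{\omega\}}\abs{\ps{u_\omega}{u_{\omega'}}}^p,\qquad\omega\in\Omega_i.
$$
This does not depend on the choice of $\omega$. By \eqref{eq:angles}, the entries are positive, they tend to $0$ as $p\to\infty$, and the row sums of $M(2)$ equal $63/6-1>1$. By continuity, there is $2<p<\infty$ for which the Perron--Frobenius eigenvalue of $M$ is $1$. \emph{We fix this value of $p$.}

Let $\omega_1,\ldots,\omega_n$ be the colors on the geodesic from $o$ to $go\neq o$. By \eqref{eq:angles} and \eqref{eq:markov}, the ratio of $\abs{\varphi(g)}$ to $\prod_{l<n}\abs{\ps{u_{\omega_l}}{u_{\omega_{l+1}}}}$ is bounded above and below by positive constants. For every subset $S\subset\Lambda$, we therefore have
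\begin{equation}\label{eq:series}
    \int_{\{g\notin G_o\,\mid\,\bar g\in S\}}\abs\varphi^p\,{\rm d}\mu\asymp\sum_{n\geq1}\ \sum_{r_{i_1}\cdots r_{i_n}\in S}M_{i_1i_2}\cdots M_{i_{n-1}i_n}.
\end{equation}
The inner sum is over all sequences of types, reduced or not. For $S=\Lambda$ it is bounded below independently of $n$, so
\begin{equation}\label{eq:divergent}
    \varphi\notin\rL^p(G).
\end{equation}

\subsection{An amenable transient Schreier graph}

The Cayley graph of $\Lambda$ is a trivalent tree with edges labeled $1,2,3$. Choose a line $(\ell_n)_{n\in\zz}$ in it, labeled alternately by $1$ and $2$. A branch is attached to each $\ell_n$ by an edge labeled $3$. We modify the graph as follows.
\begin{itemize}
    \item For $n>0$, replace this edge and its branch by a loop labeled $3$ at $\ell_n$.
    \item For $n=0$, keep only the first vertex $y_0$ of the branch, and give it loops labeled $1$ and $2$.
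    \item For $n<0$, keep the branch.
\end{itemize}
The result is the Schreier graph of a transitive action of $\Lambda$ on a set $Y$. Let $\rho$ be the representation of $\Lambda$ on $\ell^2(Y)$.

\begin{Lem}\label{lem:schreier}
The representation $\rho$ is irreducible and has almost invariant vectors. If $S$ is the stabilizer of $y_0$, then the series in \eqref{eq:series} converges.
\end{Lem}

\begin{proof}
The element $r_1r_2$ fixes $y_0$, and all its other orbits are infinite. Its invariant vectors are thus the multiples of the cyclic vector $\delta_{y_0}$, which proves irreducibility. The normalized characteristic functions of the sets $\{\ell_1,\ldots,\ell_n\}$ are almost invariant.

Let $(a_i)$ and $(b_i)$ be positive left and right eigenvectors of $M$ for the eigenvalue $1$. Define a Markov operator $\mathsf P$ on $Z=Y\times\{1,2,3\}$ by the transition probabilities
$$
    \mathsf P\bigl((y,i),(r_jy,j)\bigr)=M_{ij}\,b_j/b_i.
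$$
The measure $m(y,j)=a_jb_j$ is invariant. A word $r_{i_1}\cdots r_{i_n}$ fixes $y_0$ if and only if its inverse $r_{i_n}\cdots r_{i_1}$ does. Hence the series is bounded by a multiple of
$$
    \sum_{i,j}\sum_{n\geq0}\mathsf P^n\bigl((r_iy_0,i),(y_0,j)\bigr),
$$
and it suffices to prove that every state is transient. We use the usual comparison with the Dirichlet form (see \cite[Section~2]{Wo00}).

For real $f\in\ell^2(Z,m)$, invariance of $m$ gives
$$
    \ps{(1-\mathsf P)f}{f}=\frac12\sum_{z,z'}m(z)\mathsf P(z,z')\bigl(f(z)-f(z')\bigr)^2.
$$
The nonzero weights $m(z)\mathsf P(z,z')$ are bounded below. The undirected graph they define is connected, since $Y$ is connected and all $M_{ij}$ are positive. It contains a rooted binary tree, formed by the states $(y,i)$ where $y$ lies in the branch at $\ell_{-1}$ and $i$ labels the edge from $y$ towards the line. On a rooted binary tree, averaging over rays and applying the Cauchy--Schwarz inequality bounds the square of $f$ at the root by the sum of the squared increments of $f$. For each $z\in Z$ there is thus a constant $C_z$ with
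$$
    f(z)^2\leq C_z\ps{(1-\mathsf P)f}{f}.
$$
Apply this to $f_t=\sum_{n\geq0}t^n\mathsf P^n\delta_z$, where $0<t<1$. We get
$$
    m(z)f_t(z)=\ps{(1-t\mathsf P)f_t}{f_t}\geq t\ps{(1-\mathsf P)f_t}{f_t}\geq t\,C_z^{-1}f_t(z)^2.
$$
Letting $t\to1$ gives $\sum_n\mathsf P^n(z,z)\leq C_z\,m(z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cowling}}

\begin{proof}
Put $\pi(g)=\pi_0(g)\otimes\rho(\bar g)$. By Lemma~\ref{lem:irreducible}, an operator commuting with $\pi(N)$ has the form $1\otimes A$. If it commutes with $\pi(G)$, then $A$ is scalar by Lemma~\ref{lem:schreier}. So $\pi$ is irreducible.

The diagonal matrix coefficient of $\xi\otimes\delta_{y_0}$ equals $\varphi(g)$ when $\bar g$ fixes $y_0$, and it vanishes otherwise. It is nonzero, and it belongs to $\rL^p(G)$ by \eqref{eq:series} and Lemma~\ref{lem:schreier}.

Suppose that all matrix coefficients of $\pi$ belong to $\rL^p(G)$. By the closed graph theorem and the uniform boundedness principle, the coefficients of unit vectors then have bounded $\rL^p$-norms. Let $(\eta_n)$ be almost invariant unit vectors for $\rho$. The diagonal coefficients of $\xi\otimes\eta_n$ converge pointwise to $\varphi$. Fatou's lemma gives $\varphi\in\rL^p(G)$, which contradicts \eqref{eq:divergent}.
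\end{proof}

\end{document}
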